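\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{setup}[theo]{Setting}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dbar}{\overline{\partial}}

\begin{document}

\title[Fujiki varieties with pseudo-effective anti-canonical sheaf]
{Varieties in Fujiki's class \\ with pseudo-effective anti-canonical sheaf}
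\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the structure theorem for nef anti-canonical bundles in every
dimension, without assuming that the variety is K\"ahler or smooth, or that
its anti-canonical sheaf is nef. Let $X$ be a normal compact variety in
Fujiki's class $\cC$ such that $-K_X$ has almost semi-positive singular metrics
that are sufficiently integrable near a general MRC fiber. Then a finite
quasi-\'etale cover of $X$ is a locally constant fibration with rationally
connected fiber over a variety with canonical singularities and torsion
canonical sheaf. We also prove a converse. Examples show that the theorem fails
outside the class $\cC$ and at the borderline rate of integrability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and the main results}

The subject of this paper is the range of validity of the following statement.

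\begin{conj}\label{conj}
A compact K\"ahler manifold $X$ with $-K_X$ nef is the total space of a locally
constant fibration with rationally connected fiber over a compact K\"ahler
manifold with $c_1=0$.
\end{conj}

The semi-positive case goes back to \cite{DPS96,CDP15}, and the projective case
is due to Cao and Cao--H\"oring \cite{Cao19,CH19} (see \cite{CCM21,MWa} for klt
pairs). Matsumura--Wu \cite[Theorems 1.2, 1.3]{MWu} settled the conjecture in
dimension $3$ and listed the non-projective three-folds that occur.
Matsumura--Wang--Wu--Zhang \cite[Theorem 1.1]{MWWZ} then proved it in every
dimension. Their theorem covers, up to a quasi-\'etale cover, all K\"ahler
generalized klt pairs of Calabi--Yau type, and it is the closest earlier result.
It assumes that $X$ is K\"ahler, that the positivity comes from a nef class on
some model, and that the singularities are klt everywhere. We relax all three
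assumptions.

Let $X$ be a normal compact variety in Fujiki's class $\cC$ (i.e.,
bimeromorphic to a compact K\"ahler manifold), with a Hermitian form $\omega_X$.
A \textit{volume form} $\mu$ on $X$ is a singular Hermitian metric on
$-K_{X_\reg}$. Locally $\mu=e^{-\phi}|dz|^2$, and we set $\Ric\mu:=dd^c\phi$.
The \textit{MRC fibers} of $X$ are the images in $X$ of the fibers of the
maximally rationally connected fibration of a resolution.

\begin{defi}\label{def-adm}
We say that $X$ is \textit{admissible} if there are volume forms $\mu_i$,
numbers $\e_i>0$ and $0<\delta_i\le 1$, and analytic subsets $Z_i\subset X$
disjoint from a general MRC fiber ($i=1,2,\dots$) such that:
\begin{itemize}
\item[(a)] $\Ric\mu_i\ge-\e_i\omega_X$ on $X_\reg$;
\item[(b)] on a fixed resolution of $X$, the density of $\mu_i$ is locally
$L^{1+\delta_i}$ over $X\setminus Z_i$;
\item[(c)] $\e_i/\delta_i\to0$.
\end{itemize}
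\end{defi}

We do not require $K_X$ to be $\mathbb Q$-Cartier. A manifold with $-K_X$ nef is
admissible, with $\mu_i$ smooth and $\delta_i=1$.

\begin{theo}\label{theo-main}
A normal compact variety $X$ in the class $\cC$ is admissible if and only if
there are a finite quasi-\'etale cover $X'\to X$ and a fibration
$\varphi\colon X'\to Y'$ such that:
\begin{itemize}
\item $\varphi$ is everywhere defined and locally constant;
\item $Y'$ is in the class $\cC$, has canonical singularities, and $K_{Y'}$ is
torsion;
\item the fiber $F$ is a rationally connected admissible Moishezon variety.
\end{itemize}
In this case, the following also hold.
\begin{itemize}
\item[(1)] If $X$ is smooth, we can take $X'=X$, with $Y'$ and $F$ smooth.
\item[(2)] If $\Delta$ is an effective $\mathbb R$-divisor with
$\Ric\mu_i\ge[\Delta]-\e_i\omega_X$ for all $i$, we can take $\varphi$ locally
constant with respect to the pull-back of $\Delta$.
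\item[(3)] Definition \ref{def-adm} can be satisfied with $Z_i=\emptyset$.
\end{itemize}
\end{theo}

\begin{cor}\label{cor-cases}
The fibration of Theorem \ref{theo-main} exists for a normal compact variety $X$
in the class $\cC$ in each of the following cases:
\begin{itemize}
\item[(1)] $X$ is smooth and $-K_X$ is nef;
\item[(2)] $X$ is smooth and $-K_X$ has a positively curved singular metric
whose multiplier ideal is trivial along a general MRC fiber;
\item[(3)] $(X,\Delta)$ underlies a generalized klt pair of Calabi--Yau type:
there are a K\"ahler resolution $\pi\colon M\to X$ and an snc
$\mathbb R$-divisor $\Delta_M$ with coefficients $<1$ such that
$\Delta=\pi_*\Delta_M\ge0$ and $-(K_M+\Delta_M)$ is nef.
\end{itemize}
In $(1)$ and $(2)$ no cover is needed. In $(3)$ the fibration is locally
constant for the pair.
\end{cor}

For K\"ahler $X$, Case (3) is \cite[Theorem 1.1]{MWWZ}, which our proof does not
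use. The list of \cite[Theorem 1.3]{MWu} extends as follows.

\begin{cor}\label{cor-three}
An admissible three-fold that is not Moishezon has a finite quasi-\'etale cover
of one of three types: a variety with canonical singularities and trivial
canonical sheaf; $S\times\PP^1$, for a K3 surface $S$ with at most rational
double points; or $\PP(V)$, for a numerically flat bundle $V$ of rank $2$ on a
$2$-dimensional torus.
\end{cor}

Theorem \ref{theo-main} fails for a projective surface if (c) is weakened to the
boundedness of $\e_i/\delta_i$ (Example \ref{ex-rate}). It also fails outside
the class $\cC$, even for a three-fold with $-K_X$ semi-positive
(Example \ref{ex-hopf}).

\subsection{Strategy of the proof of Theorem \ref{theo-main}}

As in \cite{Cao19,CH19,CCM21,MWWZ}, local constancy will come from flat direct
image sheaves. The usual difficulty is that a smooth base $Y$ of the MRC
fibration contains divisors that are invisible on $X$. Flatness is therefore
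tested on $X$ or on a singular model of $Y$, using a K\"ahler form on that space.

We instead move the positivity to the normalized family $U\to Y$ of MRC fibers.
Since $K_Y$ is pseudo-effective \cite{Ou25}, we can divide $\mu_i$ by a volume
form on $Y$ with $\Ric\le0$. The key observation is that the quotient is an
almost semi-positive metric on the anti-canonical bundle of the fibers, even
along the divisors of $U$ that are contracted in $X$ (Lemma \ref{lem-transfer}).
This is a metric analogue of the comparison between the canonical class of a
foliation and that of its family of leaves (cf.\ \cite{Dru17,Ou21}). The direct
images then become numerically flat on the compact K\"ahler orbifold obtained
from $Y$ by recording multiplicities of fibers (Section \ref{sec-rel}). The idea
that bad behavior over a proper subset of the base is harmless comes from
\cite{EIM23}, and is also used in \cite{MWu}.

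Selberg's lemma next provides a quasi-\'etale cover with torsion-free monodromy.
Finally, the fibers of $U\to X$ are rationally chain connected, and a rigidity
argument for rational curves brings the locally constant structure down to $X$
(Proposition \ref{prop-descent}; a descent along small contractions is carried
out in \cite{MWWZ}). The Minimal Model Program enters only through Fujino's local
theorem \cite{Fuj26}. The converse extends an idea of M\"uller \cite{Mul}, who
treated the projective nef case.

\subsection*{Notation and Conventions}

Varieties are irreducible and reduced. A variety is called rationally connected
if it has a rationally connected projective resolution. A fibration
$X\to Y$ is \textit{locally constant} if it has local trivializations
$F\times B$ whose transition maps are locally constant with values in $\Aut(F)$.
It is so with respect to a divisor if the divisor is pulled back from $F$ in
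these trivializations. An open set is \textit{big} if its complement lies in an
analytic set of codimension $\ge2$. On a normal variety, psh functions and vector
fields extend from big open sets.

We write a metric on a line bundle as $e^{-\phi}$ and call $\phi$ a
\textit{weight}. Our normalization is $dd^c\log|s|^2=[\operatorname{div}s]$. A
singular metric $h$ on a torsion-free sheaf $V$ \textit{has curvature}
$\ge\theta$ if $dd^c\log|\xi|^2_{h^*}\ge\theta$ for all non-zero local sections
$\xi$ of $V^*$. Objects on an orbifold are compatible families of objects on its
smooth charts.

\section{Preliminary Results}

\subsection{Volume forms on normal varieties}

This subsection explains how weights and volume forms behave under modifications,
and what finite mass implies for the singularities.

\begin{lemm}\label{lem-ext}
Let $\rho\colon M\to U$ be a resolution of a normal variety, isomorphic over a
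big open set $W$. Let $G$ be a line bundle on $M$ and $\phi$ a psh weight on
$G|_W$. Over a relatively compact subset of $U$, the weight $\phi+\log|s_E|^2$
extends to a psh weight on $G+E$ for every sufficiently large $\rho$-exceptional
divisor $E$ with canonical section $s_E$.
\end{lemm}

\begin{proof}
Locally on $U$, take a non-zero section $\sigma$ of $\rho_*\mathcal O(-G)$. The
psh function $\phi+\log|\sigma|^2$ extends to $U$ and pulls back to $M$. It
suffices that $E$ dominate the exceptional part of $\operatorname{div}\sigma$.
\end{proof}

\begin{lemm}\label{lem-flex}
$(1)$ Let $p\colon M'\to M$ be a proper generically finite surjection of
manifolds. Over a relatively compact subset of $M$, there is $c>0$ with the
following property for all $0<\delta\le1$. If a volume form $\mu$ is
$L^{1+\delta}$, then so is $p^*\mu$. If $p^*\mu$ is $L^{1+\delta}$, then $\mu$ is
$L^{1+c\delta}$. In particular, admissibility does not depend on the resolution.

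$(2)$ To prove that $X$ is admissible, it suffices to check {\rm(a)} on a big
open set, with $\omega_X$ replaced by a Hermitian form $\omega_M$ on a resolution
$\pi\colon M\to X$. The same applies to the inequality in
Theorem \ref{theo-main} $(2)$.
\end{lemm}

\begin{proof}
(1) The densities satisfy $d'=|J|^2p^*d$, where $J$ is the Jacobian. This gives
the first claim. For the second, $\int d^{1+c\delta}$ is a multiple of
$\int (d')^{1+c\delta}|J|^{-2c\delta}$. By H\"older's inequality it is finite
once $|J|^{-4c/(1-c)}$ is integrable.

(2) By Hironaka's Chow lemma, we may assume that $\pi$ is a composition of
blow-ups. Then $M$ has an effective divisor whose negative is $\pi$-ample, and
hence a quasi-psh function $u$ with $dd^cu\ge\omega_M-C\pi^*\omega_X$. Replace
$(\mu_i,\e_i,\delta_i)$ with $(e^{-\e_iu}\mu_i,C\e_i,\delta_i/2)$. For $i\gg0$,
the function $e^{-6\e_iu/\delta_i}$ is integrable by Skoda's lemma, so (b)
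follows from H\"older's inequality.
\end{proof}

\begin{prop}\label{prop-rcc}
Let $X$ be a normal variety, and let $\mu$ be a volume form with
$\Ric\mu\ge-C\omega_X$ and finite mass near $x\in X$. Then $e^{-1}(x)$ is
rationally chain connected for every proper bimeromorphic morphism $e\colon U\to X$.
\end{prop}

\begin{proof}
By Fujino's analytic version \cite{Fuj26} of the Hacon--McKernan theorem, the
conclusion holds if $(X,\Delta)$ is klt near $x$ for some $\Delta\ge0$. We
construct $\Delta$ by a variant of Demailly's approximation \cite{Dem92}.

After shrinking $X$ and multiplying $\mu$ by a positive smooth function, we have
$\Ric\mu\ge0$ and a finite map $z=(z_1,\dots,z_n)$ from $X$ onto a polydisc. Put
$\sigma=dz_1\wedge\dots\wedge dz_n$ and write $\mu=e^{-u}|\sigma|^2$. Then $u$ is
psh on $X$. By strong openness \cite{GZ15} on a resolution,
$e^{-(1+1/k)u}|\sigma|^2$ has finite mass near $x$ for some integer $k\ge2$.

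Let $(\tau_a)$ be an orthonormal basis of the space of sections $\tau$ of
$-kK_{X_\reg}$ with $\int|\tau|^2\mu^{k+1}<\infty$. Remove from $X$ the preimage
of a hypersurface containing the branch locus of $z$. On the resulting Stein
manifold, apply the Ohsawa--Takegoshi theorem to the fibers of $z$. The sections
obtained extend to $X_\reg$, because $\mu$ is locally bounded below there. Thus
$\sum|\tau_a|^2\mu^{k+1}\ge c|\sigma|^2$ almost everywhere, that is,
\[
\Big(\sum|\tau_a|^2\Big)^{-1/k}\le Ce^{-(1+1/k)u}|\sigma|^2 .
\]
Let $\tau=\sum c_a\tau_a$ with independent standard complex Gaussian
coefficients. Almost surely the series converges locally uniformly on $X_\reg$.
The expectation of $|\tau|^{-2/k}$ is a finite multiple of the left-hand side
above. Hence $|\tau|^{-2/k}$ has finite mass near $x$ for some $\tau$, which
means that $(X,\frac1k\operatorname{div}\tau)$ is klt near $x$.
\end{proof}

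\subsection{Positivity of direct image sheaves}

We say that a metric $h$ on a sheaf $V$ has the \textit{extension property} if
each point has neighborhoods $B''\Subset B'$ and a constant $C$ such that, for
almost every $y\in B''$, each unit vector of $V_y$ extends to a section $s$ on
$B'$ with $\int_{B'}|s|_h^2\le C$. We use the following known results.

\begin{theo}\label{theo-known}
Let $f\colon M\to B$ be a projective fibration from a manifold onto a polydisc.
Let $G$ be a line bundle with a weight $\Phi$ such that $dd^c\Phi\ge f^*\theta$
for a smooth closed form $\theta$.

$(1)$ {\rm(\cite{BP08}, \cite[Section 4.2]{PT18})} For a section $s$ of
$kK_{M_y}+G$, put $\|s\|^{2/k}=\int_{M_y}|s|^{2/k}e^{-\Phi/k}$. If almost every
fiber has a non-zero section of finite norm, then $kK_{M/B}+G$ has a weight
$\Psi$ with $dd^c\Psi\ge f^*\theta$ that equals $\sup_{\|s\|\le1}\log|s|^2$ on
almost every fiber.

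$(2)$ {\rm(\cite{PT18}, \cite[Theorem 21.1]{HPS18})} The fiberwise $L^2$-norm
defines a metric on $f_*(\mathcal O(K_{M/B}+G)\otimes\mathcal I(\Phi))$ with
curvature $\ge\theta$ and the extension property. If all sections of $K_{M_y}+G$
are $L^2$ for almost every $y$, this sheaf has the same rank as
$f_*\mathcal O(K_{M/B}+G)$.
\end{theo}

The references treat $\theta=0$, and the general case follows by subtracting a
potential. Recall also that a metric of curvature $\ge\theta$ in rank $N$ has
determinant of curvature $\ge N\theta$.

\subsection{Flat connections on orbifold vector bundles}

In this subsection, $(\cY,\omega_\cY)$ is a compact effective K\"ahler orbifold.
The first lemma is a version with error term of the local freeness argument in
\cite{CP17,HPS18}.

\begin{lemm}\label{lem-free}
Let $V$ be a reflexive sheaf of rank $N$ on $\cY$, and let
$\theta\in c_1(V)/N$ be smooth. There is $\eta>0$ with the following property.
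If $V$ has a metric $h$ with curvature $\ge\theta-\eta\omega_\cY$ and the
extension property, then $V$ is locally free, and $|s|_h^2$ is locally integrable
for every local section $s$.
\end{lemm}

\begin{proof}
Let $\psi$ be the weight of $\det h$. The positive current
$dd^c\psi-N\theta+N\eta\omega_\cY$ has class $N\eta\{\omega_\cY\}$. Hence all
Lelong numbers of $\psi$ are $<1$ if $\eta$ is small.

Work near the origin of a chart. For almost every $y\in B''$, extend an
orthonormal basis of $V_y$ to sections $s_1,\dots,s_N$ as in the extension
property. In a fixed frame of $\det V$, their wedge product is a holomorphic
function $J_y$ with $|J_y(y)|^2=e^{\psi(y)}$. Hadamard's inequality gives
$|J_y|^{2/N}\le e^{\psi/N}\sum|s_a|_h^2$. As $\psi$ is locally bounded above,
the functions $J_y$ are uniformly bounded near $0$. If they all vanished at $0$,
we would get $e^{\psi(y)}\le C|y|^2$, contradicting the bound on Lelong numbers.
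So $J_y(0)\neq0$ for some $y$. Near $0$, the corresponding map
$\mathcal O^N\to V$ is an isomorphism in codimension $1$, hence an isomorphism.
This gives a square integrable frame.
\end{proof}

\begin{prop}\label{prop-flat}
Let $V$ be a vector bundle on $\cY$ with $c_1(V)=0$ that has metrics of curvature
$\ge-\eta\omega_\cY$ for all $\eta>0$. Then $V$ is a successive extension of
Hermitian flat bundles, and it has a flat holomorphic connection. These
connections can be chosen so that every holomorphic map $\Sym^pV\to V'$ between
such bundles is parallel.
\end{prop}

\begin{proof}
The first assertion is \cite[Corollary 2, Theorem D]{Wu23} (see also
\cite[Subsection 2.4]{MWu}) when the isotropy locus has codimension $\ge2$. In
general, apply it on $\PP(T_\cY\oplus\mathcal O)$, which has this property. The
filtration and the flat metrics are constant along the fibers, and so they
descend to $\cY$.

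For manifolds, the rest is due to Simpson \cite{Sim92}. We recall an argument
(cf.\ \cite{Den21}) that needs only Hodge theory with unitary coefficients, and
therefore applies to orbifolds. Identify $V$ smoothly with its graded bundle,
whose flat unitary connection is $\partial+\dbar$. The holomorphic structure of
$V$ is $\dbar+\alpha$, where $\alpha=\sum_{k\ge1}\alpha_k$ and $\alpha_k$ raises
the degree by $k$.

Suppose that $\partial\alpha_j=0$ for $j<k$. Then
$\dbar\alpha_k=-\sum_j\alpha_j\wedge\alpha_{k-j}$ is $\partial$-closed, so
$\partial\alpha_k=\partial\dbar u$ by the $\partial\dbar$-lemma. The gauge change
$1-u$ replaces $\alpha_k$ with $\alpha_k-\dbar u$ and keeps the lower terms. By
induction we may assume that $\partial\alpha=0$. Then $\partial+\dbar+\alpha$ is
flat.

The condition $\partial\alpha=0$ passes to tensor constructions. Let
$s=\sum s_k$ be a holomorphic section of one of them. If $\partial s_j=0$ for
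$j<k$, then $\dbar s_k=-\sum_{j<k}\alpha_{k-j}s_j$ is $\partial$-closed. Hence
$s_k$ is harmonic and $\partial s_k=0$. Thus $s$ is parallel.
\end{proof}

\section{Equi-dimensional Fibrations over K\"ahler Orbifolds}\label{sec-rel}

\subsection{The relative structure theorem}

We first fix the notation used in this section.

\begin{setup}\label{setup}
Let $f\colon M\to Y$ be a projective fibration of compact K\"ahler manifolds that
factors as $M\xrightarrow{\rho}U\xrightarrow{g}Y$. We assume that $U$ is normal,
$\rho$ is bimeromorphic, and all fibers of $g$ have dimension $r$. Let
$D\subset Y$ be an snc divisor containing every prime divisor whose pull-back to
$U$ is non-reduced. Let $m$ be a common multiple of the multiplicities of $g^*D$.

Let $\cY$ be the orbifold whose charts are the polydiscs $B\to Y$ obtained by
taking $m$-th roots of local equations of the components of $D$. It has a
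K\"ahler form $\omega_\cY$. Let $U_B$ be the normalization of $U\times_YB$. Let
$W_B\subset U_B$ be the set of smooth points, lying over the locus where $\rho$
is an isomorphism, at which $U_B\to B$ is a submersion and the fiber is immersed
in $U$. This set is big. Indeed, at a general point of a component of $g^*D$ we
have $y_1=u^a$ with $a\mid m$, and the normalized pull-back by $y_1=t^m$ is given
by $u=\zeta t^{m/a}$ with $\zeta^a=1$.

The $W_B$ form an orbifold $W$, with a map to $M$ and a submersion
$g\colon W\to\cY$. We omit the pull-back from $M$ in the notation, and set
\[
A:=-K_{W/\cY},\qquad \omega:=\omega_M+g^*\omega_\cY ,
\]
where $\omega_M$ is a K\"ahler form. A metric on $A$ is a family of volume forms
on the fibers.
\end{setup}

\begin{theo}\label{theo-rel}
In Setting \ref{setup}, let $\lambda_i=e^{-\chi_i}$ be metrics on $A$ such that
$dd^c\chi_i\ge-\e_i\omega$ and $\lambda_i$ is $L^{1+\delta_i}$ on $M_y$ for
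almost every $y$. Assume that $0<\delta_i\le1$ and $\e_i/\delta_i\to0$. Then:
\begin{itemize}
\item[(1)] There are isomorphisms $U_B\cong F\times B$ whose horizontal
foliations are compatible with all changes of charts. The monodromy group
$\Lambda\subset\Aut(F)$ embeds in a projective linear group.
\item[(2)] Suppose that $dd^c\chi_i\ge c[P]-\e_i\omega$ for all $i$, where $c>0$
and $P$ is a reduced divisor on $U$ whose components dominate $Y$. Then the
isomorphisms in $(1)$ can be chosen so that $P$ is pulled back from $F$.
\item[(3)] If $S$ is a closed positive $(1,1)$-current on $\cY$ and
$dd^c\chi_i\ge g^*S-\e_i\omega$ for all $i$, then $S=0$.
\item[(4)] For $i\gg0$, the function $y\mapsto\int_{M_y}\lambda_i$ is integrable
on $\cY$.
\end{itemize}
\end{theo}

The assumptions of this theorem are in force for the rest of the section.

\subsection{Positivity and slopes of direct images}

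Let $L$ be an $f$-very ample line bundle on $M$, and set $V(L):=g_*(L|_W)$. On a
chart this is the direct image of a reflexive sheaf on $U_B$. It is therefore
coherent, and it is reflexive because $g$ is equi-dimensional. We put
\[
c(L):=c_1(V(L))/\rank V(L)\in H^{1,1}(\cY,\mathbb R).
\]
Let $G$ be a line bundle on $W$ and $\theta$ a smooth closed real $(1,1)$-form on
$\cY$. We call $G-g^*\theta$ \textit{pseudo-effective} if, for every $\eta>0$,
there is a weight $\phi$ on $G$ with $dd^c\phi\ge g^*\theta-\eta\omega$. This
depends only on the class of $\theta$.

We also use the fiber powers $W^N\to\cY$. On them, $L$, $A$, $\omega$, and
$\chi_i$ are replaced with the sums of their pull-backs from the factors. By
equi-dimensionality, $W_B^N$ is big in the normalized main component of the fiber
power of $U_B$.

\begin{prop}\label{prop-pos}
Assume that $L+jA-g^*\theta$ is pseudo-effective for some integer $j\ge0$. Then,
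for every $\eta>0$, the sheaf $V(L)$ has a metric with curvature
$\ge\theta-2\eta\omega_\cY$ and the extension property. In particular,
$c(L)-\{\theta\}$ is pseudo-effective. The same holds on $W^N$.
\end{prop}

\begin{proof}
We write the proof for $W$; it is identical for $W^N$. Use finitely many charts,
shrinking them slightly when needed. Over each, let $M_B$ be a resolution of the
main component of $M\times_YB$ (or of its fiber power) that is projective over $B$
and unchanged over $W_B$ and over general points of $B$. Let $E$ be a large
divisor on $M_B$, exceptional over $U_B$. Then $V(L)=f_*\mathcal O(L+E)$ on $B$.
By Lemma \ref{lem-ext}, we can apply Theorem \ref{theo-known} to weights that are
given only on $W_B$.

After multiplying $\omega$ and the $\e_i$ by constants, we have a weight $\phi_L$
on $L$, smooth on $M$, with
\[
dd^c\phi_L\ge\omega-Cg^*\omega_\cY .
\]

\smallskip\noindent\textit{Step 1.} We construct a weight $\Psi$ on $L|_W$ such
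that
\begin{equation}\label{eq-psi}
\begin{gathered}
dd^c\Psi\ge g^*(\theta-\eta\omega_\cY),\\
|s|^2e^{-\Psi}\text{ is bounded on }W_y\text{ for almost every }y
\text{ and all }s\in V(L)_y.
\end{gathered}
\end{equation}
Fix a small $a>0$ and a weight $\phi$ on $L+jA$ with
$dd^c\phi\ge g^*\theta-\frac a2\omega$. For $k>j$, consider the weight
\[
\Phi:=(1-a)\phi+a\phi_L+\big(k-(1-a)j\big)\chi_i\quad\text{on }L+kA .
\]
It satisfies
\[
dd^c\Phi\ge g^*\big((1-a)\theta-aC\omega_\cY\big)+(a/2-k\e_i)\,\omega .
\]
Thus $dd^c\Phi\ge g^*(\theta-\eta\omega_\cY)$ as soon as $k\e_i\le a/2$.

By Lemma \ref{lem-ext}, applied to $\phi+\phi_L$ plus a potential from $B$, the
weight $\phi+\log|s_E|^2$ is quasi-psh on $M_B$. Sections $s\in V(L)_y$ have poles
only along $E$. Hence, with respect to smooth metrics on $M_B$,
\[
|s|^{2/k}e^{-\Phi/k}\le C_s\,e^{-\psi/k}(1+d_i)\quad\text{on }M_y .
\]
Here $d_i$ is the density of $\lambda_i$, and $\psi$ is a quasi-psh function on
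$M_B$ independent of $i$ and $k$. By Skoda's lemma and Fubini's theorem, there is
$b>0$ such that $e^{-b\psi}$ is integrable on almost every fiber, for all of our
charts. Take $k=j+\lceil 2/(b\delta_i)\rceil$. By H\"older's inequality, the
right-hand side is integrable on almost every fiber. Moreover $k\e_i\to0$, since
$\e_i/\delta_i\to0$.

For $i\gg0$, Theorem \ref{theo-known} (1) therefore gives a weight $\Psi$ on
$kK_{W/\cY}+(L+kA)=L$ satisfying \eqref{eq-psi}. It is defined by integrals over
the fibers, so the local constructions glue.

\smallskip\noindent\textit{Step 2.} Let $\Psi$ be any weight satisfying
\eqref{eq-psi}. For $i\gg0$, the weight $(1-\e_i)\Psi+\e_i\phi_L+\chi_i$ on $L+A$
has curvature $\ge g^*(\theta-2\eta\omega_\cY)$. Set
\begin{equation}\label{eq-h}
|s|_h^2:=\int_{W_y}|s|^2e^{-(1-\e_i)\Psi-\e_i\phi_L}\,\lambda_i .
\end{equation}
On almost every fiber, the integrand is at most $C_s|s_E|^{-2\e_i}\lambda_i$.
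This is integrable for $i\gg0$, again by H\"older's inequality. Hence
Theorem \ref{theo-known} (2) shows that $h$ is the required metric. The claim on
$c(L)$ follows by taking determinants and letting $\eta\to0$.
\end{proof}

\begin{prop}\label{prop-slope}
The class $L-g^*c(L)$ is pseudo-effective, the sheaf $V(L)$ is locally free, and
$c(pL)=p\,c(L)$ for all $p\ge1$.
\end{prop}

\begin{proof}
We use Viehweg's fiber product trick, as in \cite{CP17,Cao19}. Let
$N=\rank V(L)$ and $\theta\in c(L)$. The formula
$s_1\wedge\dots\wedge s_N\mapsto\det(s_a(x_b))$ defines a non-zero map from the
pull-back of $\det V(L)$ to $L^{\boxtimes N}$ on $W^N$. So
$L^{\boxtimes N}-Ng^*\theta$ is pseudo-effective. By Proposition \ref{prop-pos},
the direct image of $L^{\boxtimes N}$ has metrics of curvature
$\ge N\theta-2\eta\omega_\cY$.

Evaluation along the diagonal $W\subset W^N$ maps the pull-back of this sheaf to
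$NL$. This map is non-zero, since $s^{\boxtimes N}\mapsto s^N$. The logarithm of
its squared norm is a weight on $NL$ with curvature
$\ge g^*(N\theta-2\eta\omega_\cY)$. This proves the first assertion. The second
follows from Proposition \ref{prop-pos} and Lemma \ref{lem-free}.

By the first assertion for $L$ and for $pL$, both $pL-g^*(p\,c(L))$ and
$L-g^*c(pL)/p$ are pseudo-effective. By Proposition \ref{prop-pos}, so are both
classes $\pm(c(pL)-p\,c(L))$. Hence they vanish.
\end{proof}

\subsection{Proof of Theorem \ref{theo-rel}}

(1) Take an $f$-very ample line bundle $H$, let $N=\rank V(H)$, and put
\[
V_p:=V(pNH)\otimes(\det V(H))^{-p}\qquad(p\ge1).
\]
By Propositions \ref{prop-pos} and \ref{prop-slope}, these sheaves satisfy the
assumptions of Proposition \ref{prop-flat}. They are therefore flat, and the
multiplication maps $\Sym^pV_1\to V_p$ are parallel.

A parallel frame $s_0,\dots,s_l$ of $V_1$ over $B$ defines a map
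$\sigma\colon W_B\to\PP^l$. It is an immersion on each fiber, and it is injective
on a general fiber. The kernels of the multiplication maps are constant in this
frame, so the Zariski closure $F'$ of $\sigma(W_y)$ is the same for all very
general $y$. Thus $\sigma$ maps $W_B$ into the $r$-dimensional variety $F'$, and
$\ker d\sigma$ is an integrable complement of $T_{W_B/B}$.

The coordinate vector fields of $B$ lift to commuting vector fields in
$\ker d\sigma$, and these extend to the normal variety $U_B$. As $U_B\to B$ is
proper, their flows give $U_B\cong F\times B$. The foliation does not depend on
the parallel frame, which gives the compatibility. Finally, $\sigma$ induces an
equivariant bimeromorphic map from $F$ onto $F'$, and $F'$ spans $\PP^l$. Hence
$\Lambda$ is isomorphic to the projective monodromy group of $V_1$.

(2) Let $\widetilde P\subset M$ be the strict transform of $P$, and choose $H$
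so that $H-\widetilde P$ is also $f$-very ample. For $j\ge1/c$, the bundle
$jA-\widetilde P$ is pseudo-effective. Hence so is
$(NH-\widetilde P)+jA-Ng^*c(H)$. By Propositions \ref{prop-pos} and
\ref{prop-slope}, the subsheaf
\[
V':=V(NH-\widetilde P)\otimes(\det V(H))^{-1}\subset V_1
\]
is locally free and has metrics of curvature $\ge-\eta\omega_\cY$ for all
$\eta>0$. Since $V_1$ is semistable of degree $0$, the pseudo-effective class
$c_1(V')$ vanishes. By Proposition \ref{prop-flat}, the inclusion is parallel.
The common zero set of the sections of $V'$ on $W_B$, which is the preimage of
$P$, is therefore the preimage under $\sigma$ of a linear subspace. So it is
preserved by the flows.

(3) The class $H+A-g^*(c(H)+\{S\})$ is pseudo-effective. By
Proposition \ref{prop-pos}, so is $-\{S\}$. Hence $S=0$.

(4) Take $L=H$, $\theta\in c(H)$, and a metric $h_0$ on $V(H)$ with curvature
$\ge\theta-\eta\omega_\cY$ for a small $\eta$. The weight $\Psi$ of the quotient
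metric of $g^*h_0$ on $H$ satisfies \eqref{eq-psi}. Let $(s_a)$ be a local frame
of $V(H)$. Locally over $\cY$ we have $e^\Psi\le C\sum|s_a|^2$, because $h_0^*$
is locally bounded. We also have $e^{\phi_H}\le C\sum|s_a|^2$, because $H$ is
$f$-generated. Thus the metric $h$ defined from this $\Psi$ by \eqref{eq-h}
satisfies
\[
\int_{M_y}\lambda_i\le C\sum|s_a(y)|_h^2 .
\]
The right-hand side is locally integrable by Lemma \ref{lem-free}. \qed

\section{Proof of the Main Results}

In the first three subsections, $X$ is admissible. We may assume that $X$ is not
rationally connected, since otherwise we take $Y'$ to be a point.

\subsection{The family of MRC fibers}

Take a holomorphic model $f\colon M\to Y$ of the MRC fibration, where
$\pi\colon M\to X$ is a resolution and $M$, $Y$ are compact K\"ahler manifolds.
Let $U$ be the normalization of the image of $M$ in $X\times Y$, with projections
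\[
e\colon U\to X,\qquad g\colon U\to Y .
\]
Then $e$ is bimeromorphic, and it is finite on each fiber of $g$. After modifying
$Y$ and $M$ by flattening and resolution, $g$ is equi-dimensional and has reduced
fibers outside an snc divisor $D$.

The general fiber of $f$ is rationally connected, so all holomorphic $2$-forms on
$M$ come from $Y$. A fibration of compact K\"ahler manifolds with this property is
projective \cite{CH24}. We are therefore in Setting \ref{setup}, and we may assume
that $\pi^*\omega_X\le\omega_M$.

The manifold $Y$ is not uniruled \cite{GHS03}, so $K_Y$ is pseudo-effective by
Ou's theorem \cite{Ou25}. Let $T\in c_1(K_Y)$ be any closed positive current, and
let $\nu$ be a volume form on $Y$ with $\Ric\nu=-T$. The density of $\nu$ is
locally the exponential of a psh function, so it is bounded.

\begin{lemm}\label{lem-almost}
No $e$-exceptional divisor dominates $Y$.
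\end{lemm}

\begin{proof}
A very general point $y$ lies on no rational curve of $Y$, and $e(U_y)$ does not
meet $Z_1$. For $x\in e(U_y)$, the fiber $e^{-1}(x)$ is rationally chain
connected by Proposition \ref{prop-rcc}. It is thus contained in $U_y$, and hence
finite. As $X$ is normal, $e$ is an isomorphism near $U_y$.
\end{proof}

\begin{lemm}\label{lem-transfer}
The fiberwise volume forms $\lambda_i:=\mu_i/f^*\nu$ satisfy the assumptions of
Theorem \ref{theo-rel}.
\end{lemm}

\begin{proof}
The integrability follows from Fubini's theorem. For the curvature, let
$z_1,\dots,z_r$ be holomorphic functions on a connected open set $X_1\subset X$
that are generically independent on the fibers. Put
\[
w:=\log\frac{|dz_1\wedge\dots\wedge dz_r|^2\wedge f^*\nu}{\mu_i}.
\]
On the big open set where $\pi$ is an isomorphism, $w$ is locally the sum of
$\log|J|^2$ for a holomorphic Jacobian $J$, a psh function, and the weight of
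$\mu_i$. So $dd^cw\ge-\e_i\omega_X$ there. By normality, $w$ extends to a
quasi-psh function on all of $X_1$.

Let $W'_B\subset W_B$ be the locus where the fiber is immersed in $X$. It is
dense in every fiber of $W_B\to B$, because $e$ is finite on fibers. By
Lemma \ref{lem-almost}, it meets every divisor that dominates $B$. Hence it is
big. Near a point of $W'_B$, we can choose functions $z_1,\dots,z_r$ on $X$ that
are coordinates on the fibers. In the corresponding frame of $A$, the weight
$\chi_i$ is the pull-back of $w$. Thus $\chi_i$ is quasi-psh on $W'_B$, and so on
$W_B$. The inequality $dd^c\chi_i\ge-\e_i\omega$ holds on a dense Zariski open
set, and therefore everywhere.
\end{proof}

By Theorem \ref{theo-rel} (4) and the boundedness of $\nu$, the form $\mu_i$ has
finite total mass on $X$ for $i\gg0$. So Proposition \ref{prop-rcc} applies at
every point of $X$, and at every point of any finite quasi-\'etale cover of $X$.

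\subsection{The quasi-\'etale cover and the descent}

The group $\Lambda$ of Theorem \ref{theo-rel} is finitely generated and linear.
By Selberg's lemma, it has a torsion-free normal subgroup $\Lambda_1$ of finite
index. Let $Y_1\to Y$ be the corresponding normal Galois cover, \'etale over
$Y\setminus D$. Let $U_1$ be the normalization of $U\times_YY_1$.

Over a chart $B$ with finite group $\Gamma$, we have $U=(F\times B)/\Gamma$. The
action is diagonal, and it is given on $F$ by the local monodromy
$\Gamma\to\Lambda$. Let $\Gamma_0$ be the kernel of this map. Since $\Lambda_1$
is torsion-free, $\Gamma/\Gamma_0$ injects into $\Lambda/\Lambda_1$. Hence
$U_1\to Y_1$ is locally the projection $F\times(B/\Gamma_0)\to B/\Gamma_0$, and it
is locally constant with monodromy in $\Lambda_1$. The group $\Gamma/\Gamma_0$
acts faithfully on both factors, so its non-trivial elements have fixed loci of
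codimension $\ge2$. Thus $U_1\to U$ is quasi-\'etale.

Let $U_1\to X'\to X$ be the Stein factorization. Then $X'\to X$ is a Galois
quasi-\'etale cover. Pull $U_1$ back to a K\"ahler resolution of $Y_1$. From now
on we write $g\colon U\to Y$ for this pull-back and $e\colon U\to X'$ for its map
to $X'$. The next proposition applies to them, and it produces
$\varphi\colon X'\to Y'$.

\begin{prop}\label{prop-descent}
Let $g\colon U\to Y$ be a locally constant fibration over a compact manifold,
with normal fiber $F$ and torsion-free monodromy group. Let $e\colon U\to X'$ be
a bimeromorphic morphism onto a normal variety. Assume that $e$ is finite on the
fibers of $g$ and has rationally chain connected fibers. Then there are a
bimeromorphic morphism $q\colon Y\to Y'$ onto a normal variety and a locally
constant fibration $\varphi\colon X'\to Y'$ whose pull-back by $q$ is $g$.
\end{prop}

\begin{proof}
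Let $\gamma\colon\PP^1\to e^{-1}(x)$ be a rational curve. The pull-back of $U$ by
$g\circ\gamma$ is $F\times\PP^1$. Let $\tilde e\colon F\times\PP^1\to X'$ be the
induced map, and write $\gamma(t)=(a(t),t)$. The map
$(s,t)\mapsto\tilde e(a(s),t)$ contracts the diagonal of $\PP^1\times\PP^1$ to
$x$. Nearby curves of bidegree $(1,1)$ map into a Stein neighborhood of $x$ and
meet the diagonal, so they also map to $x$. Hence this map is constant. Since $e$
is finite on fibers, $a$ is constant. By the rigidity lemma and the identity
theorem, $\tilde e(p,t)$ is then independent of $t$ for all $p\in F$. Following
chains of rational curves, we obtain:
\begin{itemize}
\item[$(*)$] If $e(U_y)$ meets $e(U_{y'})$, then some parallel transport
$\iota\colon U_y\to U_{y'}$ satisfies $e\circ\iota=e$.
\end{itemize}

Let $q\colon Y\to Y'$ be the Stein factorization of the holomorphic map
$y\mapsto e_*[U_y]$ to the Barlet space of $X'$. By $(*)$, the map $q\circ g$ is
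constant on the fibers of $e$.

Let $C$ be a fiber of $q$. Take a flat trivialization $F\times B$ and a point
$y_0\in C\cap B$. By $(*)$, the set $C\cap B$ is covered by the analytic sets
\[
\{y\in B \mid e(\iota p,y)=e(p,y_0)\text{ for all }p\in F\},
\]
where $\iota$ runs over the countable monodromy group. Each irreducible component
of $C\cap B$ lies in one of them. So the map $e(\cdot,y)$ is locally constant in
$y\in C$. Consequently, the monodromy along $C$ preserves the finite map
$e|_{U_{y_0}}$. It is therefore a finite group, and hence trivial.

It follows that $g$ is a product over a neighborhood of $C$. Thus $g$ is the
pull-back of a locally constant fibration $U'\to Y'$. The map $e$ is constant on
the fibers $\{p\}\times C$ of $U\to U'$, so it factors through a bimeromorphic
morphism $e'\colon U'\to X'$. Each fiber of $e'$ lies in a single fiber of
$U'\to Y'$, so $e'$ is finite. By normality it is an isomorphism. Comparing
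dimensions shows that $q$ is bimeromorphic.
\end{proof}

\subsection{The base, the fiber, and the boundary}

Let $T\in c_1(K_Y)$ be any closed positive current on the new base $Y$, which is
again non-uniruled. Let $T'$ be the part of $T$ that does not charge the
exceptional locus of $q$. The proof of Lemma \ref{lem-transfer} applies to
$U=X'\times_{Y'}Y$, with $D=\emptyset$ and the pulled-back forms $\mu_i$. Where
$q$ is an isomorphism, we have
\begin{equation}\label{eq-curv}
dd^c\chi_i=\Ric\mu_i+g^*T .
\end{equation}
Since $dd^c\chi_i+\e_i\omega$ is positive on all of $W$, it dominates $g^*T'$.
Theorem \ref{theo-rel} (3) gives $T'=0$. Hence every closed positive current in
$c_1(K_Y)$ is a $q$-exceptional $\mathbb R$-divisor.

As $c_1(K_Y)$ is a rational class, $K_Y$ is numerically equivalent to an effective
$\mathbb Q$-divisor. On a compact K\"ahler manifold, $\kappa(K_Y)\ge\kappa(G)$ for
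every $\mathbb Q$-line bundle $G$ with $c_1(G)=c_1(K_Y)$ \cite{Wan21}. So $Y$ has
a non-zero pluricanonical form. Its divisor is $q$-exceptional, by what we have
just shown. This means that $K_{Y'}$ is torsion and that $Y'$ has canonical
singularities.

The fiber $F$ is resolved by a general fiber of $f$, which is projective and
rationally connected. Restricting the $\lambda_i$ to almost any fiber shows that
$F$ is admissible.

We next prove Assertion (2). By Theorem \ref{theo-rel} (2), we can choose the flat
structure at the outset so that the components of $\Delta$ dominating the base are
pulled back from $F$. Any other component of the pull-back of $\Delta$ is the
preimage of a prime divisor of $Y'$. Let $Q\subset Y$ be the strict transform of
that divisor. Then \eqref{eq-curv} gives $dd^c\chi_i\ge c\,g^*[Q]-\e_i\omega$ for
some $c>0$, which contradicts Theorem \ref{theo-rel} (3).

For Assertion (1), let $X$ be smooth. Then $X'\to X$ is \'etale by purity, so $F$
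and $Y'$ are smooth. The Galois group $G$ preserves $\varphi$ and its horizontal
foliation. The stabilizer of a point of $Y'$ acts freely on $F$, so its order
divides $\chi(F,\mathcal O_F)=1$. Hence $G$ acts freely on $Y'$, and $X\to Y'/G$
is the required fibration.

\subsection{The converse}

The following proposition proves the remaining implication and Assertion (3), and
so completes the proof of Theorem \ref{theo-main}.

\begin{prop}\label{prop-converse}
If $X$ is in the class $\cC$ and $\varphi\colon X'\to Y'$ is as in
Theorem \ref{theo-main}, then $X$ is admissible with $Z_i=\emptyset$.
\end{prop}

\begin{proof}
Let $U\to Y$ be the pull-back of $\varphi$ to a K\"ahler resolution of $Y'$, and
let $M$ be a K\"ahler resolution of $U$. By \cite{CH24}, we are in
Setting \ref{setup} with $D=\emptyset$. Fix a general fiber $\widetilde F$ of $f$,
which resolves $F$. Let $\lambda_i$, $\e_i$, $\delta_i$ be data for $F$ as in
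Definition \ref{def-adm}. The sets $Z_i$ are empty, since $F$ is its own MRC
fiber.

Take an $f$-very ample $H$ with a smooth weight $\phi_H$ whose curvature on
$\widetilde F$ is sufficiently large. Put $k=\lceil1/\e_i\rceil$, and let $(s_a)$
be a basis of the sections of $H-kK_F$ on a big open subset of $F$. The curvature
of $e^{-\phi_H}\lambda_i^{k+1}$ is large, uniformly in $i$. By
Lemma \ref{lem-ext} and the Ohsawa--Takegoshi extension from points of
$\widetilde F$, the density of $\sum|s_a|^2e^{-\phi_H}\lambda_i^{k+1}$ is bounded
below by a positive constant. Hence the density of
\[
\lambda_i':=\Big(\sum|s_a|^2e^{-\phi_H}\Big)^{-1/k}
\]
is at most a constant times the $(1+1/k)$-th power of that of $\lambda_i$. So
$\lambda'_i$ is $L^{1+\delta_i/2}$ on $\widetilde F$ for $i\gg0$.

For a polydisc $B$, every line bundle on $\widetilde F\times B$ comes from
$\widetilde F$, because $\widetilde F$ is rationally connected. We can therefore
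choose flat trivializations $U_B\cong F\times B$ in which $H$ is the pull-back of
$H|_{\widetilde F}$ on a big open set. The transition matrices of
$V^{(k)}:=g_*((H+kA)|_W)$ are then constant matrices multiplied by units that do
not depend on $k$. With $N=\rank V^{(0)}$, the bundle
$(V^{(k)})^{\otimes N}\otimes(\det V^{(0)})^{-1}$ is thus flat.

Since $\kappa(Y)=0$, linear representations of $\pi_1(Y)$ have virtually abelian
image \cite[Theorems 5.1, 7.8]{Cam04}. On a finite \'etale cover, our flat bundle
is therefore a successive extension of flat line bundles. So it is numerically
flat, and by \cite[Theorem 1.18]{DPS94} it has smooth metrics with arbitrarily
small curvature. By evaluation we obtain a weight $\Psi$ on $H+kA$ with
$dd^c\Psi\ge-C\omega$, where $C$ is independent of $k$, such that $e^\Psi$ is
comparable to $\sum|s_a|^2$ locally over $Y$.

Let $\nu$ be the volume form on $Y'$ given by a trivialization of a multiple of
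$K_{Y'}$. It is Ricci-flat on $Y'_\reg$ and has bounded density on $Y$. Set
\[
\mu_i:=e^{-(\Psi-\phi_H)/k}\wedge f^*\nu .
\]
Then $\Ric\mu_i\ge-C'\e_i\omega_M$ on a big open subset of $X'$. Over $B$, the
form $\mu_i$ is comparable to $e^{u/k}\lambda'_i\wedge\nu$, where $u$ is the
difference between $\phi_H$ and the pull-back of $\phi_H|_{\widetilde F}$. This
function is independent of $i$, and it has logarithmic singularities on a common
resolution of $f^{-1}(B)$ and $\widetilde F\times B$. By H\"older's inequality,
$\mu_i$ is $L^{1+\delta_i/3}$ there for $i\gg0$. Lemma \ref{lem-flex} now shows
that $X'$ is admissible with $Z_i=\emptyset$.

Finally, pull the resulting forms back to the Galois closure of $X'\to X$ and
take the geometric mean of their conjugates. These means descend to $X$. They
satisfy Definition \ref{def-adm} by H\"older's inequality and
Lemma \ref{lem-flex}.
\end{proof}

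\subsection{The corollaries and two examples}

\begin{proof}[Proof of Corollary \ref{cor-cases}]
In (1), the definition of nefness gives smooth forms $\mu_i$. In (2), let every
$\mu_i$ be the given metric and let $Z_i$ be the zero set of its multiplier
ideal. By \cite{GZ15}, Condition (b) holds with a fixed $\delta>0$. In (3), take
smooth metrics on $-(K_M+\Delta_M)$ with curvature $\ge-\omega_M/i$, and multiply
them by the canonical singular metric of $\Delta_M$. The resulting volume forms
are $L^{1+\delta}$ for a fixed $\delta>0$ and satisfy
$\Ric\mu_i\ge[\Delta_M]-\omega_M/i$. We conclude by Lemma \ref{lem-flex} (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-three}]
After base change by the index-one cover of $Y'$, we may assume that $K_{Y'}$ is
trivial. If $\dim Y'\le1$, then $M$ is projective, which is excluded. If
$\dim Y'=3$, we obtain the first type. Otherwise $F=\PP^1$, and the minimal
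resolution of $Y'$ is a K3 surface or a torus.

In the K3 case, $Y'$ is simply connected, so $\varphi$ is a product. In the other
case, $Y'$ is itself a torus. The monodromy group is abelian, so after a finite
\'etale cover it fixes a point of $\PP^1$. It then lifts to a triangular subgroup
of $\mathrm{GL}_2$. The associated bundle $V$ is an extension of flat line
bundles, and hence is numerically flat.
\end{proof}

\begin{ex}\label{ex-rate}
Let $E$ be an elliptic curve, and let $X$ be the blow-up of $E\times\PP^1$ at a
point of $E\times\{0\}$. The strict transforms of $E\times\{0\}$ and
$E\times\{\infty\}$ form a smooth anti-canonical divisor $\{s=0\}$. Fix a smooth
volume form $dV$, and for $0<t<1$ put $\mu_t=|s|_{dV}^{-2(1-t)}dV$. Then
$\Ric\mu_t\ge t\Ric(dV)\ge-Ct\omega_X$, and $\mu_t$ is $L^{1+t}$. Thus (a) and (b)
hold with $\e_i\to0$ and $\e_i/\delta_i$ bounded. A cover as in
Theorem \ref{theo-main} would be a $\PP^1$-bundle over an elliptic curve. This is
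impossible, because $K_X^2=-1$.
\end{ex}

\begin{ex}\label{ex-hopf}
Let $\mathcal H=(\mathbb C^2\setminus\{0\})/\langle2\rangle\to\PP^1$ be the Hopf
surface. Let $S\to\PP^1$ be the conic bundle obtained by blowing up
$\PP^1\times\PP^1$ at one point. The three-fold $X=\mathcal H\times_{\PP^1}S$ is a
principal elliptic bundle over $S$. So $-K_X$ is the pull-back of the ample bundle
$-K_S$, and it is semi-positive.

As $\mathcal H$ contains no rational curve, all rational curves of $X$ lie in the
conics of $X\to\mathcal H$. The fiber in Theorem \ref{theo-main} would therefore
have to be a $\PP^1$ of anti-canonical degree $2$. But the rational curves through
a point of a singular conic have degree $1$, and the same holds on every finite
\'etale cover. Hence the theorem does not extend to all compact complex manifolds.
\end{ex}

\end{document}
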